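\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bL}{\mathbb L}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
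\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}

\title[Exclusion in doubly stochastic random environments]{Hydrodynamic limit of simple exclusion processes in doubly stochastic random environments under the $H_{-1}$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the simple exclusion process on $\Z^d$, $d\geq1$, with stationary ergodic jump rates which are doubly stochastic but not symmetric. The rates are bounded and of finite range, their symmetric part is elliptic, and the local drift satisfies the $H_{-1}$ condition known from the central limit theorem for a single walker. We prove that, in almost every environment and for every measurable initial profile, the diffusively rescaled system has a hydrodynamic limit in path space. The limit equation is $\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho)$, with a non-random continuous matrix $D(\rho)$ which in general depends on the density. Neither mixing of the environment nor a sector condition is assumed. For shear flows the $H_{-1}$ condition is also necessary. Examples include flows with a square integrable stream tensor and the totally asymmetric exclusion process on the randomly oriented Manhattan lattice in dimension $d\geq4$.
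\end{abstract}

\maketitle

\section{Introduction}

In the simple exclusion process a particle at $x$ attempts to jump to $y$ at rate $p_{x,y}$, and the jump is suppressed if $y$ is occupied. We let the rates form a stationary ergodic field on $\Z^d$ and we take them \emph{doubly stochastic}: at each site the total incoming and outgoing rates agree. The antisymmetric part of the rates is then divergence free, so the system is a lattice gas stirred by a frozen incompressible random flow. Bernoulli measures are invariant but not reversible. Assuming the $H_{-1}$ condition on the local drift, we prove a quenched hydrodynamic limit in infinite volume, in every dimension, with equation
\begin{equation}\label{pde}
\partial_t\rho=\nabla\cdot\bigl(D(\rho)\nabla\rho\bigr)
\end{equation}
(Theorem \ref{main}). We also show that a shear flow violating the $H_{-1}$ condition has no such limit (Proposition \ref{shear}).

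For symmetric rates the problem is well understood. Self-duality reduces it to the homogenization of one random walk, and the limit equation is linear. This approach goes back to Nagy \cite{N}, was developed in \cite{F1,GJ}, and was carried out by Faggionato \cite{F} for general ergodic conductances on point processes. Without symmetry the density no longer satisfies a closed equation, and one faces a true non-gradient system. Varadhan's method (see \cite{KL}) has been applied to reversible dynamics with i.i.d.\ site disorder in \cite{FM,Q}, and a quantitative theory for reversible non-gradient exclusion is given in \cite{FGW}. The non-reversible results known to us concern translation invariant rates. Mean zero exclusion processes were treated by Xu \cite{X} and Komoriya \cite{Ko} through the sector condition, which comes from a decomposition of the rates into bounded cycles \cite{V}. For non-zero drift and $d\geq3$, Landim and Yau \cite{LY} solved the fluctuation--dissipation equation by an expansion in orthogonal polynomials.

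For one walker in a doubly stochastic environment, Kozma and T\'oth \cite{KT} proved the central limit theorem under the $H_{-1}$ condition. The continuum analogue is due to Oelschl\"ager \cite{O}, and refinements can be found in \cite{T1,T2}. The $H_{-1}$ condition says that the flow is a superposition of small cycles with square integrable weights. These weights may be unbounded, and the sector condition may then fail already for one particle. We are not aware of an earlier diffusive hydrodynamic limit for exclusion in a random environment of this kind, even with bounded weights.

Our proof has three parts. First, we bound the entropy production in macroscopic boxes, uniformly in the initial law. We use weighted local entropies as Fritz did in \cite{Fr}, and we use the cycles to cancel the entropy carried by the flow across the boundary. Second, we take a two-scale limit of the first order correction to local equilibrium (for one walker, two-scale convergence is used in \cite{Fh}). At each density the limit is a function on the finite subsets of $\Z^d$, and it solves a linear hierarchy which couples sets of sizes $n-1$, $n$ and $n+1$. This hierarchy is what remains of duality. Third, we prove a Liouville theorem: a finite energy solution of the hierarchy is determined by its slope. Fick's law follows.

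The Liouville theorem is the main step. Formally, the flow does not contribute to the energy identity. With square integrable weights, however, the term which ought to vanish is not known to be integrable. For $d\geq3$ we truncate in the size of the sets, with estimates of the graded sector type \cite{LY,SVY,HTV}, and at each size $n\geq2$ we use a cutoff in the environment which is built from the solution itself. For $d\leq2$ we truncate in space, starting from Varadhan's boundary estimate for closed forms \cite[Appendix 3]{KL}.

To summarize: (i) the dynamics is non-reversible and non-gradient, with no sector condition; (ii) the environment is only ergodic; (iii) for nearest-neighbor jumps our assumptions are those made in \cite{KT} for one walker; (iv) the initial law is subject to no entropy or smoothness condition. On the other hand, we do not cover the degenerate rates and the amorphous geometries allowed in \cite{F} in the symmetric case.

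\smallskip
{\bf Outline of the paper.} Section \ref{s:ass} contains the assumptions and the definition of $D(\rho)$. The hydrodynamic limit is stated in Section \ref{s:hl} and illustrated in Section \ref{s:ex}. Section \ref{s:dual} treats cycles and duality. We prove the Liouville theorem in Section \ref{s:liou} and construct $D(\rho)$ in Section \ref{s:corr}. Section \ref{s:ent} bounds the entropy production, Section \ref{s:fick} derives Fick's law, and Section \ref{s:proof} completes the proof. Appendix \ref{a:uniq} proves uniqueness for \eqref{pde}, and Appendix \ref{a:shear} deals with shear flows.

\section{Basic assumptions and effective diffusion matrix}\label{s:ass}

We write $e_1,\dots,e_d$ for the canonical basis and $\La_r:=\{x\in\Z^d:|x|_\infty\leq r\}$. A \emph{bond} is an unordered pair of nearest neighbors. We fix an integer $R\geq1$ and $\kappa\in(0,1]$, and set $Q:=\La_R$.

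\subsection{Basic assumptions}
Let $\Omega$ be the set of arrays $\om=(p_{x,y})_{x,y\in\Z^d}$ such that
\begin{itemize}
\item[(A1)] $0\leq p_{x,y}\leq1$, $p_{x,y}=0$ unless $0<|x-y|_\infty\leq R$, and $p_{x,y}+p_{y,x}\geq2\kappa$ if $\{x,y\}$ is a bond;
\item[(A2)] $\sum_yp_{x,y}=\sum_yp_{y,x}$ for all $x$.
\end{itemize}
With the product topology $\Omega$ is compact and metrizable. Shifts act by $p_{x,y}(\theta_z\om)=p_{x+z,y+z}(\om)$, and we put $\partial_jg:=g\circ\theta_{e_j}-g$ for functions $g$ on $\Omega$. The \emph{local drift} is $b:=\sum_yy\,p_{0,y}$. We fix a probability measure $\cP$ on $\Omega$, with expectation $\E$, such that
\begin{itemize}
\item[(A3)] $\cP$ is stationary and ergodic for $(\theta_z)_{z\in\Z^d}$;
\item[(A4)] ($H_{-1}$ condition) for $i=1,\dots,d$,
\[
\|b_i\|_{-1}:=\sup\Bigl\{\E[b_ig]:g\in L^2(\cP),\ \sum_j\E[(\partial_jg)^2]\leq1\Bigr\}<\infty .
\]
\end{itemize}
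Assumption (A4) means that $|k|^{-2}$ is integrable against the spectral measure of $b_i$ on $[-\pi,\pi)^d$. It implies $\E[b]=0$. Note that (A1) allows one-way bonds.

We set $s_{x,y}:=\frac12(p_{x,y}+p_{y,x})$ and $a_{x,y}:=\frac12(p_{x,y}-p_{y,x})$. Then $|a_{x,y}|\leq s_{x,y}$, and by (A2)
\begin{equation}\label{divfree}
\sum_{x\in A,\,y\notin A}a_{x,y}=0\qquad\text{for every finite }A\subset\Z^d .
\end{equation}

\subsection{Harmonic functions of finite sets}
The letters $A,B$ denote finite subsets of $\Z^d$, and we omit the braces around singletons. The set $A^{x,y}$ is the image of $A$ under the transposition of $x$ and $y$. Given a function $u$ of $A$ with $u(\emptyset)=0$, its part of \emph{degree} $n$ is $u_n(A):=u(A)\one_{\{|A|=n\}}$. We set
\[
\nabla_{x,y}u(B):=u(B\cup y)-u(B\cup x),\qquad
\Xi_{x,y}(u):=\Bigl(\sum_B\nabla_{x,y}u(B)^2\Bigr)^{1/2}.
\]
Here and in all similar sums, $B$ runs over the sets containing neither $x$ nor $y$.

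\begin{Definition}
$\cH$ is the space of measurable functions $u(\om,A)$ such that, almost surely,
\[
u(\theta_z\om,A)-u(\theta_z\om,A')=u(\om,A+z)-u(\om,A'+z)\quad\text{whenever }|A|=|A'|,
\]
and such that $\|u\|^2:=\frac12\sum_y\E[s_{0,y}\,\Xi_{0,y}(u)^2]<\infty$. Two functions are identified if their difference a.s.\ depends only on $\om$ and $|A|$. The \emph{slope} of $u$ is the vector $(\E[u(e_i)-u(0)])_{i\leq d}$.
\end{Definition}

If $\sigma$ is the transposition of $x$ and $y$, then $\sqrt2\,\Xi_{x,y}(u)=\|u\circ\sigma-u\|_{\ell^2}$. The right-hand side is subadditive in the permutation $\sigma$, and $\sigma$ is a product of fewer than $2|x-y|_1$ bond transpositions. Hence
\begin{equation}\label{move}
\E[\Xi_{x,y}(u)^2]\leq4|x-y|_1^2\sum_i\E[\Xi_{0,e_i}(u)^2]\leq4\kappa^{-1}|x-y|_1^2\|u\|^2 .
\end{equation}
It follows that $\cH$ is a Hilbert space. Its scalar product is written $(u,v)$, and different degrees are orthogonal. We denote by $\lambda_\xi\in\cH$ the function of degree one with $\lambda_\xi(x)=\xi\cdot x$.

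For $(\alpha,\beta)\in[-1,1]^2$ we define
\begin{equation}\label{hier}
\bL_{\alpha,\beta}u(A):=\sum_{x\in A,\,y\notin A}\Bigl\{(s_{x,y}+\alpha a_{x,y})\bigl[u(A^{x,y})-u(A)\bigr]+\beta a_{x,y}\bigl[u(A\cup y)-u(A\setminus x)\bigr]\Bigr\}.
\end{equation}
By \eqref{divfree} this does not depend on the representative of $u\in\cH$. We call $u$ \emph{harmonic} if a.s.\ $\bL_{\alpha,\beta}u(A)=0$ for all $A$. To a density $\rho\in[0,1]$ we associate
\begin{equation}\label{ab}
\chi:=\rho(1-\rho),\qquad\alpha:=2\rho-1,\qquad\beta:=2\sqrt\chi,
\end{equation}
and we then write $\bL_\rho$ for $\bL_{\alpha,\beta}$.

\begin{Theorem}\label{corr}
For all $(\alpha,\beta)\in[-1,1]^2$ and $\xi\in\R^d$ there is exactly one harmonic $u^\xi\in\cH$ with slope $\xi$. In particular, $u^\xi$ is linear in $\xi$.
\end{Theorem}

\begin{Definition}
The \emph{effective diffusion matrix} $D(\rho)$ is the symmetric matrix such that $\xi\cdot D(\rho)\xi=\|u^\xi\|^2$ for all $\xi$, with $(\alpha,\beta)$ given by \eqref{ab}.
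\end{Definition}

Define also the symmetric matrix $D_s$ by $\xi\cdot D_s\xi:=\min\{\|u\|^2:u\in\cH\text{ has slope }\xi\}$. The minimizer has degree one, so $D_s$ is the usual homogenized matrix of the conductances $s_{x,y}$.

\begin{Proposition}\label{propD}
\begin{itemize}
\item[(i)] $D$ is continuous on $[0,1]$ and $D(\rho)\geq D_s\geq\kappa I$. If the rates are symmetric, then $D\equiv D_s$.
\item[(ii)] $D(\rho)=D(1-\rho)$. For $\rho=1$ the function $u^\xi$ has degree one.
\item[(iii)] If $d\geq3$, then $D(1/2)\leq CI$ with $C$ depending only on $d,R,\kappa$.
\end{itemize}
\end{Proposition}

For $\rho=1$, $u^\xi$ is thus the harmonic coordinate of the walk with rates $p_{x,y}$. So $2D(0)=2D(1)$ is the covariance of the martingale which governs the central limit theorem for one walker. Theorem \ref{corr} and Proposition \ref{propD} are proved in Sections \ref{s:liou} and \ref{s:corr}.

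\section{Hydrodynamic limit}\label{s:hl}

For $\eta\in\{0,1\}^{\Z^d}$ let $\eta^{x,y}$ be the configuration with $\eta_x$ and $\eta_y$ exchanged, and let $f^{x,y}(\eta):=f(\eta^{x,y})$. For every $\om\in\Omega$ the operator
\begin{equation}\label{gen}
\cL f=\sum_{x,y}p_{x,y}\eta_x(1-\eta_y)(f^{x,y}-f)=\sum_{\{x,y\}}\bigl(s_{x,y}+a_{x,y}(\eta_x-\eta_y)\bigr)(f^{x,y}-f),
\end{equation}
defined on local functions, generates a Feller process. By (A2) the Bernoulli product measures $\nu_\rho$ are invariant \cite[Chapter VIII]{Li}. We write $\mathbb P^\e_{\om,\mathfrak m}$ for the law of the process $(\eta(t))_{t\geq0}$ with generator $\e^{-2}\cL$ and initial law $\mathfrak m$. The empirical measure is given by $\pi^\e(\varphi):=\e^d\sum_x\varphi(\e x)\eta_x$, and $\pi^\e_t$ is its value at $\eta(t)$.

Let $\cK$ be the set of measurable functions $\R^d\to[0,1]$ with the weak$^*$ topology of $L^\infty$. It is compact and metrizable. We put $\widehat D(\rho):=\int_0^\rho D(r)\,dr$ and
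\[
\Gamma_\varphi(\rho):=\sum_{i,j}\int_{\R^d}\partial^2_{ij}\varphi(x)\,\widehat D_{ij}(\rho(x))\,dx,\qquad\rho\in\cK,\ \varphi\in C_c^\infty(\R^d).
\]

\begin{Definition}\label{weak}
A \emph{weak solution} of \eqref{pde} on $[0,T]$ is a continuous path $t\mapsto\rho_t\in\cK$ such that $\nabla\rho\in L^2([0,T]\times[-K,K]^d)$ for all $K$, and
\[
\int\varphi\rho_t\,dx-\int\varphi\rho_0\,dx=\int_0^t\Gamma_\varphi(\rho_s)\,ds\qquad\text{for all }t\leq T,\ \varphi\in C_c^\infty(\R^d).
\]
\end{Definition}

\begin{Theorem}\label{main}
Let $d\geq1$ and assume {\rm(A1)--(A4)}. There is a translation invariant measurable set $\Omega_{\rm typ}$ with $\cP(\Omega_{\rm typ})=1$ such that the following holds for all $\om\in\Omega_{\rm typ}$, $T>0$ and $\rho_0\in\cK$.

Equation \eqref{pde} has a unique weak solution $(\rho_t)_{t\leq T}$ starting from $\rho_0$. Let $(\mathfrak m_\e)_{\e>0}$ be probability measures on $\{0,1\}^{\Z^d}$ under which $\pi^\e(\varphi)\to\int\varphi\rho_0\,dx$ in probability for every $\varphi\in C_c(\R^d)$. Then, for all $\varphi\in C_c(\R^d)$ and $\delta>0$,
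\begin{equation}\label{HL}
\lim_{\e\downarrow0}\mathbb P^\e_{\om,\mathfrak m_\e}\Bigl(\sup_{0\leq t\leq T}\Bigl|\pi^\e_t(\varphi)-\int\varphi\rho_t\,dx\Bigr|>\delta\Bigr)=0 .
\end{equation}
\end{Theorem}

Equivalently, $(\pi^\e_t)_{t\leq T}$ converges in probability to $(\rho_t\,dx)_{t\leq T}$ in the Skorohod space of paths of Radon measures.

\section{Some applications}\label{s:ex}

\subsection{Flows with a stream tensor}
Let $(h_{ij})$ be an antisymmetric matrix of stationary square integrable fields. Take nearest-neighbor rates satisfying (A1) and (A3), with
\[
a_{x,x+e_j}=\sum_i\bigl(h_{ij}(x-e_i)-h_{ij}(x)\bigr).
\]
Then (A2) holds, and (A4) follows by summation by parts. For $d=2$ this is a flow along the level lines of a random stream function. No decay of correlations is needed, and $h$ may be unbounded.

\subsection{The randomly oriented Manhattan lattice}
Let $d\geq2$ and orient each lattice line parallel to an axis by an independent fair coin. Particles jump along bonds at rate $1$, in the prescribed direction only. Assumptions (A1)--(A3) hold. The field $b_i\circ\theta_x$ is constant in $x_i$ and i.i.d.\ in the other $d-1$ coordinates, so (A4) holds exactly when $d\geq4$. In these dimensions the totally asymmetric exclusion process on the Manhattan lattice therefore has a diffusive hydrodynamic limit. Here no bounded stream tensor exists, since there are arbitrarily large boxes in which all parallel lines have the same orientation.

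\subsection{Mean zero exclusion}
Let $p_{x,y}=p(y-x)$ satisfy (A1) and $\sum_yy\,p(y)=0$. Theorem \ref{main} gives the hydrodynamic limit for the model of \cite{X} in infinite volume, in all dimensions and for all measurable profiles.

\subsection{Shear flows}
Let $d\geq2$. We call $\cP$ a \emph{shear flow} if it satisfies (A3) and the non-zero rates are among
\[
p_{x,x\pm e_1}=\tfrac12\pm c_x,\qquad p_{x,x\pm e_j}=\tfrac12\quad(j\geq2),
\]
where $|c_x|\leq\frac12$ and $c_x$ does not depend on $x_1$. Then $b=2c_0e_1$.

\begin{Proposition}\label{shear}
Let $\cP$ be a shear flow.
\begin{itemize}
\item[(i)] Suppose that {\rm(A4)} fails. Let $\mathfrak m_\e$ be the product measure with density $1$ on $\La_{1/\e}$ and $1/2$ elsewhere. Then, for $\cP$-a.e.\ $\om$, there is no $T>0$ and no continuous path $(\rho_t)_{t\leq T}$ in $\cK$ for which \eqref{HL} holds.
\item[(ii)] If {\rm(A4)} holds and $d\geq3$, then $D_{11}(\rho)\geq\frac12+2(2\rho-1)^2\|b_1\|_{-1}^2$.
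\end{itemize}
\end{Proposition}

Thus a shear flow has a diffusive hydrodynamic limit if and only if it satisfies (A4). Moreover, wide layers with alternating drift make $\|b_1\|_{-1}$ finite but as large as we wish. By (ii) and Proposition \ref{propD}(iii), the ratio $D_{11}(0)/D_{11}(1/2)$ is then arbitrarily large. In particular, \eqref{pde} is in general nonlinear.

\section{Cycles and duality}\label{s:dual}

\subsection{Cycle decomposition}
A \emph{cycle} is a sequence $\gamma=(x_0,\dots,x_k=x_0)$ of sites. The notation $\sum_{(x,y)\in\gamma}$ stands for a sum over its steps. We let $\one_\gamma(x,y)$ be the number of steps $(x,y)$ minus the number of steps $(y,x)$. For nearest-neighbor rates the next lemma is the construction of the stream tensor in \cite{KT}.

\begin{Lemma}\label{cycles}
There are finitely many cycles $\gamma$ contained in $Q$, and functions $h_\gamma\in L^2(\cP)$, such that a.s.
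\begin{equation}\label{cyc}
a_{x,y}(\om)=\sum_\gamma\sum_{z\in\Z^d}h_\gamma(\theta_z\om)\one_{\gamma+z}(x,y)\qquad\text{for all }x,y .
\end{equation}
\end{Lemma}

\begin{proof}
For $y\in Q\setminus0$ let $\gamma_y$ jump from $0$ to $y$ and return along a shortest nearest-neighbor path. The flow $\tilde a:=a-\frac12\sum_{y,z}a_{z,z+y}\one_{\gamma_y+z}$ is stationary, divergence free and supported on bonds. The function $V_i:=\tilde a_{0,e_i}$ differs from $\frac12\sum_yy_ia_{0,y}$ by a finite sum of terms $g\circ\theta_z-g$ with $g$ bounded. Also $\sum_yy_is_{0,y}=\frac12\sum_yy_i(s_{0,y}-s_{-y,0})$ is such a sum. Hence $\|V_i\|_{-1}<\infty$.

With $\Delta:=\sum_i\partial_i^*\partial_i$, this means that $V_i=\Delta^{1/2}g_i$ for some $g_i\in L^2(\cP)$ of mean zero. Since $\sum_i\partial_i^*V_i=0$, ergodicity gives $\sum_i\partial_i^*g_i=0$. The operators $\partial_i\Delta^{-1/2}$ extend to contractions on the functions of mean zero. Thus $h_{ij}:=\partial_i\Delta^{-1/2}g_j-\partial_j\Delta^{-1/2}g_i$ lies in $L^2(\cP)$ and satisfies $\sum_i\partial_i^*h_{ij}=V_j$. This is \eqref{cyc} for $\tilde a$, with the cycles $(0,e_i,e_i+e_j,e_j,0)$, $i<j$, and the weights $h_{ij}$.
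\end{proof}

We put $\bar h:=1+\sum_\gamma|h_\gamma|$ and $\bar h_z:=\bar h\circ\theta_z$. We also let $\partial\La_r$ be the set of $z$ such that $Q+z$ meets both $\La_r$ and its complement.

\subsection{Duality}
For a finite range, antisymmetric and divergence free $c=(c_{x,y})$ define
\begin{align*}
\cA^cf&:=\sum_{\{x,y\}}c_{x,y}(\eta_x-\eta_y)(f^{x,y}-f),\\
\bA^cu(A)&:=\sum_{x\in A,\,y\notin A}c_{x,y}\bigl\{\alpha[u(A^{x,y})-u(A)]+\beta[u(A\cup y)-u(A\setminus x)]\bigr\}.
\end{align*}
When $c=\one_\gamma$ we write $\cA^\gamma$ and $\bA^\gamma$. For $\rho\in(0,1)$ the functions $\zeta_A:=\prod_{x\in A}\chi^{-1/2}(\eta_x-\rho)$ form an orthonormal basis of $L^2(\nu_\rho)$. The following computation is the same as for translation invariant rates \cite{LY,SVY}.

\begin{Lemma}[Duality]\label{duality}
Let $\rho\in(0,1)$ and let $\alpha,\beta$ be as in \eqref{ab}. Then $\cA^c\zeta_A=(\bA^c\zeta_\cdot)(A)$ and $\cL\zeta_A=(\bL_\rho\zeta_\cdot)(A)$, where $\bA^c$ and $\bL_\rho$ act on the variable $A$.
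\end{Lemma}

\begin{proof}
Only pairs with $x\in A$, $y\notin A$ contribute, and for these $\zeta_A^{x,y}=\zeta_{A^{x,y}}$. Since $\zeta_x^2=1-\alpha\chi^{-1/2}\zeta_x$,
\[
(\eta_x-\eta_y)(\zeta_{A^{x,y}}-\zeta_A)=-\sqrt\chi\,\zeta_{A\setminus x}(\zeta_x-\zeta_y)^2=\alpha(\zeta_{A^{x,y}}+\zeta_A)+\beta(\zeta_{A\cup y}-\zeta_{A\setminus x}).
\]
The sign in front of $\zeta_A$ is irrelevant, because $\sum_{x\in A,y\notin A}c_{x,y}=0$.
\end{proof}

\subsection{The bilinear form}
Fix any $(\alpha,\beta)\in[-1,1]^2$. The operator $\bA^{\gamma+z}$ leaves $A\setminus(Q+z)$ fixed and acts as a finite matrix on $A\cap(Q+z)$. This matrix is antisymmetric. Indeed, let $c=\one_{\gamma+z}$. The diagonal vanishes, and the entry $(A,A^{x,y})$ is $\alpha c_{x,y}$ for $x\in A$, $y\notin A$. The entry $(A,A\cup y)$ is $\beta\sum_{x\in A}c_{x,y}$, while the entry $(A\cup y,A)$ is $-\beta\sum_{x\notin A}c_{y,x}=\beta\sum_{x\in A}c_{y,x}$.

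Let $\Pi_zu$ be $u$ minus its average over the permutations of $Q+z$. Since $\bA^{\gamma+z}$ annihilates this average, antisymmetry gives $\bA^{\gamma+z}=\Pi_z\bA^{\gamma+z}\Pi_z$. With $\Xi_z(u):=\sum_{x\neq y\in Q+z}\Xi_{x,y}(u)$ we have $\|\Pi_zu\|_{\ell^2}\leq C\,\Xi_z(u)$. Therefore the form
\[
\fb_z(u,v):=\frac12\sum_ys_{z,y}\sum_B\nabla_{z,y}u(B)\nabla_{z,y}v(B)-\sum_\gamma h_\gamma(\theta_z\om)\sum_A\Pi_zv(A)\,\bA^{\gamma+z}u(A)
\]
satisfies
\begin{equation}\label{bz}
|\fb_z(u,v)|\leq C\bar h_z\,\Xi_z(u)\,\Xi_z(v),\qquad\fb_z(v,v)=\frac12\sum_ys_{z,y}\Xi_{z,y}(v)^2 .
\end{equation}
If $v$ is supported on finitely many sets, \eqref{cyc} and a summation by parts give
\begin{equation}\label{parts}
-\sum_Av(A)\,\bL_{\alpha,\beta}u(A)=\sum_z\fb_z(u,v).
\end{equation}

Let $\cC\subset\cH$ be the linear span of the functions
\[
v_{g,A_0}(\om,A):=\sum_zg(\theta_z\om)\one_{\{A=A_0+z\}},\qquad g\in L^\infty(\cP),\ A_0\neq\emptyset .
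\]
They have slope zero. If $v\in\cC+\{\lambda_\xi:\xi\in\R^d\}$, then $\Xi_0(v)$ is bounded. By \eqref{move} and \eqref{bz},
\[
\cB_{\alpha,\beta}(u,v):=\E[\fb_0(u,v)]
\]
is thus defined whenever one argument is of this type, and it is then continuous on $\cH$ in the other argument. It is affine in $(\alpha,\beta)$, and
\begin{equation}\label{Bprop}
\begin{gathered}
\cB_{\alpha,\beta}(v,v)=\|v\|^2,\qquad\cB_{\alpha,\beta}(v,u)=\cB_{-\alpha,-\beta}(u,v),\\
\cB_{\alpha,\beta}(u,v_{g,A_0})=-\E[g\,\bL_{\alpha,\beta}u(A_0)].
\end{gathered}
\end{equation}
The last identity follows from \eqref{parts} and stationarity. In particular, $u$ is harmonic if and only if $\cB_{\alpha,\beta}(u,\cdot)$ vanishes on $\cC$. Since $v_{1,\{0\}}$ is the zero element of $\cH$, we also get
\begin{equation}\label{cons}
\E[\bL_{\alpha,\beta}u(0)]=0\qquad\text{for all }u\in\cH .
\end{equation}

\section{A Liouville theorem}\label{s:liou}

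\begin{Theorem}\label{liouville}
Let $(\alpha,\beta)\in[-1,1]^2$. If $u\in\cH$ is harmonic and has slope zero, then $u=0$.
\end{Theorem}

We fix such a function $u$. Its part of degree one is sublinear in the mean:
\begin{equation}\label{sublin}
\max_{x\in\La_\ell}\E[(u(x)-u(0))^2]=o(\ell^2).
\end{equation}
Indeed, $(u(ke_i)-u(0))/k$ converges in $L^2$ by the mean ergodic theorem. A fixed shift changes it by $O(1/k)$ in $L^2$, so the limit is constant and equals the $i$-th component of the slope. Moving along one axis at a time gives \eqref{sublin}.

\subsection{Dimension $d\geq3$}
We call $f$ \emph{stationary} if $f(\theta_z\om,A)=f(\om,A+z)$.

\begin{Lemma}\label{trace}
Let $d\geq3$, and let $f\in\cH$ have degree $n\geq2$. Then $f$ has a unique representative such that a.s.\ $f(B\cup x)\to0$ as $|x|\to\infty$, for all $B$. This representative is stationary, and
\begin{itemize}
\item[(i)] a.s.\ the set $\{A\ni0:|f(A)|>\delta\}$ is finite for all $\delta>0$;
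\item[(ii)] $\E\sum_{A\ni0,z}f(A)^2\leq C(d,\kappa)\,n\|f\|^2$ for all $z\neq0$.
\end{itemize}
\end{Lemma}

\begin{proof}
For a bond $e\not\ni0$ put $g(e)^2:=\sum_{A\ni0}(f(A^e)-f(A))^2$. By stationarity of the increments,
\begin{equation}\label{fiber}
\E\sum_eg(e)^2=2\sum_i\E\sum_B|B|\,\nabla_{0,e_i}f(B)^2\leq2\kappa^{-1}n\|f\|^2 .
\end{equation}
The same holds with any site in place of $0$. So a.s., for each $B$ with $n-1$ points, the function $x\mapsto f(B\cup x)$ has finite Dirichlet energy on $\Z^d$. By the Sobolev inequality it is the sum of a constant $c(B)$ and a function in $\ell^{2d/(d-2)}$. For each bond $e$, the difference $f(B^e\cup x)-f(B\cup x)$ is square summable in $x$, because $\Xi_e(f)<\infty$. Hence $c(B)$ does not depend on $B$. Subtracting it gives the required representative, which is stationary by uniqueness.

Let $z=z_0,z_1,\dots$ be an infinite self-avoiding nearest-neighbor path which avoids $0$. Let $\sigma_k$ be the permutation obtained by applying in turn the transpositions of its first $k$ bonds. If $A\ni0,z$, then for large $k$ we have $\sigma_kA=B\cup z_k$ with $B$ independent of $k$. So $f(\sigma_kA)\to0$. Each $\sigma_k$ permutes the sets containing $0$, and Minkowski's inequality gives
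\[
U(z):=\Bigl(\sum_{A\ni0,z}f(A)^2\Bigr)^{1/2}\leq\sum_{k\geq1}g(\{z_{k-1},z_k\}).
\]
We now let every coordinate move away from zero, choosing the coordinate which moves by P\'olya's urn with one initial ball of each of $d$ colors (as in \cite{LP}). After $k$ steps the position is uniform on a set of $\binom{k+d-1}{d-1}$ points. Averaging over the path yields
\[
U(z)\leq C\sum_e(1+\operatorname{dist}(e,z))^{1-d}g(e).
\]
The kernel is square summable since $d\geq3$. With \eqref{fiber} this proves (ii). It also shows that $U(z)\to0$ as $|z|\to\infty$. This proves (i), because $U(z)\geq|f(A)|$ whenever $A\ni0,z$.
\end{proof}

We use these representatives for $u_n$, $n\geq2$, and we normalize $u(0)=0$. For $v\in\cH$ of degree $n\geq1$ put
\[
\cT_n(v):=\frac12\sum_y\E\Bigl[a_{0,y}\sum_Bu_{n+1}(B\cup\{0,y\})\nabla_{0,y}v(B)\Bigr].
\]
Lemma \ref{trace}(ii) gives $|\cT_n(v)|\leq C\sqrt n\,\|u_{n+1}\|\,\|v\|$. Let $t_n:=\cT_n(u_n)$ and $t_0:=0$.

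\begin{Lemma}\label{energy}
$\|u_n\|^2\leq\beta(t_{n-1}-t_n)$ for all $n\geq1$.
\end{Lemma}

This lemma proves Theorem \ref{liouville} for $d\geq3$. Indeed, it gives
\[
\sum_{k\leq n}\|u_k\|^2\leq C\sqrt n\,\|u_n\|\,\|u_{n+1}\|,
\]
and the right-hand side tends to zero along a subsequence because $\sum_n\|u_n\|\|u_{n+1}\|<\infty$.

\begin{proof}[Proof of Lemma \ref{energy}]
The rates $q_{x,y}:=s_{x,y}+\alpha a_{x,y}$ are non-negative and doubly stochastic, with symmetric part $s_{x,y}$.

\smallskip
$\bullet$ \emph{Case $n=1$.} The equation reads $\sum_y\{q_{x,y}(u(y)-u(x))+F_{x,y}\}=0$, where $F_{x,y}:=\beta a_{x,y}u(\{x,y\})$ is antisymmetric, stationary and square integrable. Fix $\delta>0$, a smooth $\varphi\geq0$ with compact support and integral one, and put $\varphi_x:=\varphi(x/\ell)$. Let $\Phi$ be a convex function with $\Phi'(r)=(-\delta\ell)\vee(r\wedge\delta\ell)$. Write $\Phi_x:=\Phi(u(x))$ and $w_x:=\Phi'(u(x))$. Since $0\leq\Phi''\leq1$,
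\[
w_x(u(y)-u(x))\leq\Phi_y-\Phi_x-\tfrac12(w_y-w_x)^2 .
\]
Multiplying the equation by $\varphi_xw_x$ and summing, we get
\begin{equation}\label{deg1}
\frac12\sum_{x,y}\varphi_xq_{x,y}(w_y-w_x)^2\leq\sum_{x,y}\varphi_xq_{x,y}(\Phi_y-\Phi_x)-\frac12\sum_{x,y}F_{x,y}(\varphi_yw_y-\varphi_xw_x).
\end{equation}
By \eqref{cyc}, the first sum on the right equals
\[
-\frac12\sum_{x,y}s_{x,y}(\varphi_y-\varphi_x)(\Phi_y-\Phi_x)+\alpha\sum_{\gamma,z}h_\gamma(\theta_z\om)\sum_{(x,y)\in\gamma+z}(\varphi_x+\varphi_y-2\varphi_z)(\Phi_y-\Phi_x).
\]
As $|\Phi_y-\Phi_x|\leq\delta\ell|u(y)-u(x)|$ and $h_\gamma\in L^2$, its expectation is $O(\delta\ell^d)$. Replacing $\varphi_y$ by $\varphi_x$ in the last sum of \eqref{deg1} also costs $O(\delta\ell^d)$ in expectation.

Next, $|w_y-w_x|\leq|u(y)-u(x)|$. By \eqref{sublin}, $w_y-w_x=u(y)-u(x)$ with probability tending to one, uniformly over the pairs in the sums. By uniform integrability we may thus replace $w_y-w_x$ by $u(y)-u(x)$ at a cost $o(\ell^d)$. We take expectations, divide by $\ell^d$ and let $\ell\to\infty$. This gives $\|u_1\|^2\leq C\delta-\beta t_1$, and $\delta$ is arbitrary.

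\smallskip
$\bullet$ \emph{Case $n\geq2$: the test function.} For stationary $f$ of degree $n$ let $\sM[f]:=\frac1n\E\sum_{A\ni0}f(A)$. If $f(x,A)$ is jointly stationary and is non-negative or summable, then
\begin{equation}\label{mtp}
\sM\Bigl[\sum_{x\in A}f(x,A)\Bigr]=\E\sum_{A\ni0}f(0,A).
\end{equation}
Fix $\delta,K>0$ and define
\begin{gather*}
w:=\operatorname{sgn}(u_n)(|u_n|-\delta)_+,\qquad W_x:=\sum_{A\ni x}w(A)^2,\qquad\psi_x:=(1+W_x/K)^{-2},\\
\bar\psi(A):=\frac1n\sum_{x\in A}\psi_x,\qquad v:=\bar\psi\,w .
\end{gather*}
By Lemma \ref{trace}(i), $W_x$ is a.s.\ finite, although it need not be integrable. Hence $\psi_x\uparrow1$ as $K\to\infty$. Moreover $\sM[v^2]\leq\sM[\bar\psi w^2]=\frac1n\E[\psi_0W_0]\leq K$. Using the bijection $A\mapsto A^{0,y}$ we obtain
\begin{equation}\label{Wlip}
\bigl|\sqrt{W_y}-\sqrt{W_0}\bigr|\leq\Xi_{0,y}(w)\leq\Xi_{0,y}(u)\in L^2(\cP).
\end{equation}
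Since $r\mapsto r(1+r^2)^{-2}$ is Lipschitz, \eqref{Wlip} gives $|\psi_y-\psi_0|\sqrt{W_0}\leq C\,\Xi_{0,y}(u)$ with $C$ independent of $K$. Now
\[
\nabla_{0,y}v(B)=\bar\psi(B\cup y)\nabla_{0,y}w(B)+\tfrac1n(\psi_y-\psi_0)w(B\cup0).
\]
So, by dominated convergence, $v\to w$ in $\cH$ as $K\to\infty$. In the same way $w\to u_n$ in $\cH$ as $\delta\to0$.

\smallskip
$\bullet$ \emph{Case $n\geq2$: the terms changing the degree.} Write $\bL^0:=\bL_{\alpha,0}$. Using $\sum_ya_{x,y}=0$, the equation for $|A|=n$ becomes
\[
0=\bL^0u_n(A)+\beta\sum_{x\in A,\,y\notin A}a_{x,y}u_{n+1}(A\cup y)+\frac\beta2\sum_{x\neq y\in A}a_{x,y}\nabla_{x,y}u_{n-1}(A\setminus\{x,y\}).
\]
Each of the three terms is stationary and square integrable for $\sM$, the second one by Lemma \ref{trace}(ii). We multiply by $v$, apply \eqref{mtp}, and use the antisymmetry of $a$ in the second term. This gives
\begin{equation}\label{tested}
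0=\sM[v\,\bL^0u_n]-\beta\cT_n(v)+\frac\beta2\sum_y\E\Bigl[a_{0,y}\sum_Bv(B\cup\{0,y\})\nabla_{0,y}u_{n-1}(B)\Bigr].
\end{equation}
Let $K\to\infty$ and then $\delta\to0$. The second term tends to $-\beta t_n$. The third tends to $\beta t_{n-1}$ by dominated convergence, as $|v|\leq|u_n|$. It remains to prove that
\begin{equation}\label{diag}
\limsup_{K\to\infty}\sM[v\,\bL^0u_n]\leq-\|w\|^2 .
\end{equation}

\smallskip
$\bullet$ \emph{Case $n\geq2$: proof of \eqref{diag}.} We have $|u_n-w|\leq\delta$, and $u_n-w=\delta\operatorname{sgn}w$ where $w\neq0$. Hence $w\,\bL^0u_n\leq w\,\bL^0w$, and so
\begin{equation}\label{diag2}
\sM[v\,\bL^0u_n]\leq\frac12\sM[\bar\psi\,\bL^0(w^2)]-\frac12\sum_y\E\Bigl[q_{0,y}\sum_B\bar\psi(B\cup0)\nabla_{0,y}w(B)^2\Bigr].
\end{equation}
All sums converge absolutely, because $\sM[\bar\psi w^2]$ and $\|w\|$ are finite. The last term, with its sign, tends to $-\|w\|^2$.

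In the first term we move $\bL^0$ onto $\bar\psi$. By \eqref{divfree} the adjoint of $\bL^0$ has rates $q_{y,x}$. Thus \eqref{mtp} gives
\[
\sM[\bar\psi\,\bL^0(w^2)]=\frac1n\sum_y\E\Bigl[q_{y,0}(\psi_y-\psi_0)\Bigl(W_0-\sum_{A\ni0,y}w(A)^2\Bigr)\Bigr].
\]
The sum over $A\ni0,y$ is integrable by Lemma \ref{trace}(ii), so its contribution vanishes as $K\to\infty$. For the remaining part put $\vartheta(r):=Kr/(K+r)$, so that $\psi_x=\vartheta'(W_x)$. Note that $\psi_0W_y$ is integrable by \eqref{Wlip}. Since $\vartheta$ is bounded and $q$ is doubly stochastic,
\begin{align*}
\sum_y\E[q_{y,0}(\psi_y-\psi_0)W_0]&=\sum_y\E\bigl[q_{0,y}\{\vartheta'(W_0)(W_y-W_0)-\vartheta(W_y)+\vartheta(W_0)\}\bigr]\\
&=\sum_y\E\Bigl[q_{0,y}\frac{K^2(W_y-W_0)^2}{(K+W_0)^2(K+W_y)}\Bigr].
\end{align*}
By \eqref{Wlip} the fraction is at most $2\,\Xi_{0,y}(u)^2$, and it tends to zero a.s. Therefore the first term in \eqref{diag2} tends to zero, which proves \eqref{diag}.
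\end{proof}

\subsection{Dimension $d\leq2$}
Lemma \ref{trace} is not available here, and we keep all degrees together. Given a large integer $\ell$, choose the representative of $u$ for which each $u_n$ has zero sum over the subsets of $\La_{4\ell}$. For $x\in\La_{3\ell}$ put
\[
V(x):=\Bigl(\sum_{A:\,x\in A\subset\La_{3\ell}}u(A)^2\Bigr)^{1/2}.
\]
As in \eqref{Wlip}, $|V(x)-V(y)|\leq\Xi_{x,y}(u)$.

\begin{Lemma}\label{Vsmall}
$\E\sum_{x\in\La_{3\ell}}V(x)^2=o(\ell^{d+2})$.
\end{Lemma}

\begin{proof}
The spectral gap of nearest-neighbor symmetric exclusion in $\La_{4\ell}$ is at least $c(d)\ell^{-2}$, for any number of particles (it equals the gap for one particle \cite{CLR}). Hence
\[
\sum_{A\subset\La_{4\ell}}u(A)^2\leq C\ell^2\sum_{e\subset\La_{4\ell}}\Xi_e(u)^2,
\]
where $e$ runs over bonds. For $x\in\La_{3\ell}$ and $y\in\La_{4\ell}\setminus\La_{3\ell}$ we have
\[
V(x)^2\leq2\,\Xi_{x,y}(u)^2+2\sum_{B\subset\La_{3\ell}}u(B\cup y)^2 .
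\]
The sets $B\cup y$ are all distinct. Averaging over $y$ and using \eqref{move}, we get $\E[V(x)^2]\leq C\ell^2\|u\|^2$. The same bound holds for each $u_n$, with the same constant, and $V(x)^2$ is additive over degrees. By dominated convergence it is therefore enough to prove, for fixed $n$, that
\begin{equation}\label{varn}
\E\sum_{A\subset\La_{4\ell}}u_n(A)^2=o(\ell^{d+2}).
\end{equation}
For $n=1$ this follows from \eqref{sublin}.

Let $n\geq2$. To $\mathbf x=(x_1,\dots,x_n)\in\La_{4\ell}^n$ we associate an $n$-point set $A(\mathbf x)$ by placing the points in turn, the $k$-th one at the first free site among $x_k,x_k+e_1,\dots$. Put $f(\mathbf x):=u(A(\mathbf x))$. If $\mathbf x$ and $\mathbf x'$ are neighbors in $\Z^{dn}$, then $A(\mathbf x)$ and $A(\mathbf x')$ are joined by at most $C_n$ moves of one point along a bond. Each move is used by at most $C_n$ such pairs. Thus, with $\nabla f$ the lattice gradient in the cube $\La_{4\ell}^n$,
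\[
\E\sum_{\mathbf x}|\nabla f|^2\leq C_n\ell^d\|u_n\|^2,\qquad\E\sum_{\operatorname{diam}\mathbf x>K}|\nabla f|^2\leq C_n\ell^d\delta_K .
\]
Here $\delta_K\to0$ as $K\to\infty$, since it is a tail of the series $\sum_i\E\sum_B\nabla_{0,e_i}u_n(B)^2$.

The Sobolev--Poincar\'e inequality in the cube gives $\|f-\bar f\|_2\leq C_n\ell\|\nabla f\|_p$ for $p=2dn/(dn+2)\in[1,2)$. Here $\bar f$ is the mean and the norms refer to the uniform probability. The tuples of diameter at most $K$ form a vanishing fraction of the cube as $\ell\to\infty$. So H\"older's inequality yields
\[
\sum_{\mathbf x}(f-\bar f)^2\leq C_n\ell^2\Bigl(o(1)\sum_{\mathbf x}|\nabla f|^2+\sum_{\operatorname{diam}\mathbf x>K}|\nabla f|^2\Bigr).
\]
The left-hand side dominates $\sum_{A\subset\La_{4\ell}}u_n(A)^2$, because $u_n$ has zero sum. Letting $\ell\to\infty$ and then $K\to\infty$ proves \eqref{varn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville} for $d\leq2$]
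For an integer $r\in[\ell,2\ell]$ take $v(A):=u(A)\one_{\{A\subset\La_r\}}$ in \eqref{parts}. Then $\sum_z\fb_z(u,v)=0$. If $Q+z$ does not meet $\La_r$, the corresponding term vanishes. If $Q+z\subset\La_r$, it equals $\fb_z(v,v)$, because $\fb_z$ only couples sets which agree outside $Q+z$. If $z\in\partial\La_r$, we use \eqref{bz} and $\Xi_{x,y}(v)\leq V(x)+V(y)$. For fixed $K$ and large $\ell$ this gives
\begin{equation}\label{cacc}
\sum_{z\in\La_{\ell/2}}\sum_i\sum_{B\subset\La_K+z}\nabla_{z,z+e_i}u(B)^2\leq CM_rY_r,
\end{equation}
where
\[
M_r:=\max\{V(x):\bigl||x|_\infty-r\bigr|\leq2R\},\qquad Y_r:=\sum_{z\in\partial\La_r}\bar h_z\,\Xi_z(u).
\]

Let $\operatorname{Av}$ denote the average over $r\in[\ell,2\ell]$. Since $\bar h\,\Xi_0(u)\in L^1(\cP)$, we have $\E\operatorname{Av}Y_r\leq C\ell^{d-1}$. We claim that $\E\operatorname{Av}M_r^2=o(\ell^2)$. For $d=1$ this is immediate from Lemma \ref{Vsmall}. For $d=2$ the set $S_k:=\{|x|_\infty=k\}$ is a closed path of length $8k$, so
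\[
\max_{S_k}V^2\leq\frac1{8k}\sum_{x\in S_k}V(x)^2+\sum_{\text{bonds }\{x,y\}\subset S_k}\Xi_{x,y}(u)(V(x)+V(y)).
\]
We sum over $k\in[\ell-2R,2\ell+2R]$. By Lemma \ref{Vsmall} and the Cauchy--Schwarz inequality the result has expectation $o(\ell^3)$, which proves the claim.

By Markov's inequality there is an $r$, depending on $\om$, for which $M_r^2$ and $Y_r$ are both at most three times their averages. Hence the left-hand side of \eqref{cacc}, divided by $\ell^d$, tends to zero in probability. By the ergodic theorem $\E\sum_{B\subset\La_K}\nabla_{0,e_i}u(B)^2=0$ for all $K$ and $i$. Thus $u=0$.
\end{proof}

\section{Proofs of Theorem \ref{corr} and Proposition \ref{propD}}\label{s:corr}

\begin{proof}[Proof of Theorem \ref{corr}]
Uniqueness is Theorem \ref{liouville}. For existence, write $\cB:=\cB_{\alpha,\beta}$ and let $\bar\cC$ be the closure of $\cC$ in $\cH$. The functionals $\cB(w,\cdot)$, $w\in\cC$, are dense in the dual of $\bar\cC$. Indeed, if $v\in\bar\cC$ is annihilated by all of them, then $v$ has slope zero and is harmonic for $(-\alpha,-\beta)$ by \eqref{Bprop}. So $v=0$.

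We can therefore choose $w^k\in\cC$ such that $\cB(\lambda_\xi+w^k,\cdot)\to0$ in the dual norm. Since
\[
\|w^k-w^j\|^2=\cB(w^k-w^j,w^k-w^j)\leq o(1)\|w^k-w^j\|,
\]
the sequence $\lambda_\xi+w^k$ converges in $\cH$. Its limit $u^\xi$ has slope $\xi$, and $\cB(u^\xi,\cdot)$ vanishes on $\cC$.
\end{proof}

Define the matrix $D^\sharp$, which need not be symmetric, by
\begin{equation}\label{Dsharp}
\xi'\cdot D^\sharp\xi:=\cB(u^\xi,\lambda_{\xi'}).
\end{equation}
As $\|\lambda_\xi+w^k\|^2=\cB(\lambda_\xi+w^k,\lambda_\xi)+o(1)$, we have $\|u^\xi\|^2=\xi\cdot D^\sharp\xi$. So $D(\rho)$ is the symmetric part of $D^\sharp(\rho)$. By \eqref{bz} we also get $\|u^\xi\|\leq C|\xi|$, uniformly in $(\alpha,\beta)$.

\begin{proof}[Proof of Proposition \ref{propD}]
(i) Let $(\alpha_k,\beta_k)\to(\alpha,\beta)$. Since $\cB$ is affine in the parameters, every weak limit point of the corresponding functions $u^\xi$ is harmonic for $(\alpha,\beta)$ and has slope $\xi$. By uniqueness, $u^\xi$ is weakly continuous in $(\alpha,\beta)$. By \eqref{Dsharp}, both $D^\sharp$ and $D$ are continuous. The bound $D\geq D_s$ holds by definition, and $D_s\geq\kappa I$ by Jensen's inequality. If $a\equiv0$, the minimizer defining $D_s$ is orthogonal to $\cC$, hence harmonic.

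(ii) Let $\tilde w^k$ and $\tilde u^\xi$ correspond to $(-\alpha,-\beta)$. By \eqref{Bprop}, $\cB(\lambda_\xi+w^k,\lambda_\xi+\tilde w^k)$ tends both to $\|u^\xi\|^2$ and to $\|\tilde u^\xi\|^2$. Moreover, the isometry $u_n\mapsto(-1)^{n-1}u_n$ maps harmonic functions for $(\alpha,\beta)$ to harmonic functions for $(\alpha,-\beta)$ and preserves the slope. Hence $\|u^\xi\|$ is even in $\alpha$. If $\beta=0$ the degrees decouple, and uniqueness shows that $u^\xi$ has degree one.

(iii) For $(\alpha,\beta)=(0,1)$ and $v\in\cC$, formulas \eqref{hier} and \eqref{Bprop} give
\[
\cB(\lambda_\xi,v)=(\lambda_\xi,v)-\frac12\sum_y\xi\cdot y\,\E[a_{0,y}v(\{0,y\})].
\]
By Lemma \ref{trace}(ii) its modulus is at most $C(d,R,\kappa)|\xi|\|v\|$. The claim follows from $\|w^k\|^2=-\cB(\lambda_\xi,w^k)+o(1)$.
\end{proof}

\section{Typical environments and entropy production}\label{s:ent}

Fix a sequence $(g_k)$ which is dense in $C(\Omega)$.

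\begin{Definition}[Set $\Omega_{\rm typ}$]\label{typ}
$\Omega_{\rm typ}$ is the set of $\om$ which satisfy \eqref{cyc} and
\begin{equation}\label{ergo}
\lim_{\e\downarrow0}\e^d\sum_x\varphi(\e x)g(\theta_x\om)=\E[g]\int\varphi\,dx\qquad\text{for all }\varphi\in C_c(\R^d),
\end{equation}
whenever $g\in C(\Omega)$, $g=\bar h^2$ or $g=(h_\gamma-g_k)^2$.
\end{Definition}

This set is measurable and translation invariant, and it has probability one by the ergodic theorem. Until the end of Section \ref{s:proof} the process evolves in a fixed environment $\bar\om\in\Omega_{\rm typ}$, and $\e\leq1$. We write $\mu_t$ for the law of $\eta(t)$. Constants may depend on $\bar\om$, on $T$, on the macroscopic region and on the test functions. They never depend on $\e$ or on the initial law.

Let $\mathsf d_r(\mu,\mu')$ be the $\ell^2$ distance between the square roots of the marginals of $\mu$ and $\mu'$ on $\{0,1\}^{\La_r}$. It increases with $r$. For a bond $e\subset\La_r$ put $\cD^r_e(\mu):=\mathsf d_r(\mu,\mu^e)^2\leq2$, where $\mu^e$ is the image of $\mu$ under $\eta\mapsto\eta^e$.

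\begin{Proposition}\label{entropy}
For all $K,T>0$ and every initial law,
\begin{equation}\label{dir}
\int_0^T\sum_{e\subset\La_{K/\e}}\cD^{K/\e}_e(\mu_t)\,dt\leq C\e^{2-d}.
\end{equation}
\end{Proposition}

\begin{proof}
We may assume that all marginals are strictly positive: mix the initial law with $\nu_{1/2}$, and let the weight of the latter tend to zero at the end. Let $\La=\La_r$, write $\mu=\mu_t$, and let $\mu_\La$ be its marginal. The relative entropy $H_r$ of $\mu_\La$ with respect to the uniform law lies in $[0,|\La|\log2]$, and $\e^2\frac d{dt}H_r=\mu(\cL\log\mu_\La)$.

\smallskip
$\bullet$ \emph{Jumps inside $\La$.} We use $v\log(v'/v)\leq v'-v-(\sqrt{v'}-\sqrt v)^2$. By (A1) and (A2), these jumps contribute at most
\[
-\kappa\sum_{e\subset\La}\cD^r_e+\sum_{x,y\in\La}p_{x,y}\,\mu(\eta_y-\eta_x)=-\kappa\sum_{e\subset\La}\cD^r_e+2\sum_{x\in\La,\,y\notin\La}a_{x,y}\,\mu(\eta_x).
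\]

\smallskip
$\bullet$ \emph{Jumps across the boundary.} Let $x\in\La$ and $y\in\La_{r+2R}\setminus\La$. For a configuration $\sigma$ on $\La\setminus x$, let $m_{ij}=m_{ij}(\sigma)$ be the probability that $\eta_x=i$, $\eta_y=j$ and $\eta=\sigma$ on $\La\setminus x$. The pair $\{x,y\}$ contributes
\begin{equation}\label{bdry}
\sum_\sigma(p_{x,y}m_{10}-p_{y,x}m_{01})\log\frac{m_{00}+m_{01}}{m_{11}+m_{10}}.
\end{equation}
Put $\Phi(v_0,v_1,v_2):=v_1\log\frac{v_0+v_1}{v_2+v_1}$ and $\Theta_{x,y}(\mu):=\sum_\sigma\Phi(m_{00},m_{10},m_{11})$. From $\log(1+v)\leq v$ we get
\begin{align*}
m_{10}\log\frac{m_{00}+m_{01}}{m_{11}+m_{10}}&\leq\Phi(m_{00},m_{10},m_{11})+|m_{01}-m_{10}|,\\
-m_{01}\log\frac{m_{00}+m_{01}}{m_{11}+m_{10}}&\leq-\Phi(m_{00},m_{01},m_{11})+|m_{01}-m_{10}|.
\end{align*}
The gradient of $w\mapsto\Phi(w_0^2,w_1^2,w_2^2)$ on $(0,\infty)^3$ is bounded by $C|w|$, because $w_1\log(|w|/w_1)\leq|w|$. By the Cauchy--Schwarz inequality, $\Theta_{x,y}$ is therefore Lipschitz for $\mathsf d_{r+2R}$, with a universal constant. So \eqref{bdry} is at most
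\[
2a_{x,y}\Theta_{x,y}(\mu)+Cs_{x,y}\,\mathsf d_{r+2R}(\mu,\mu^{x,y}).
\]

\smallskip
$\bullet$ \emph{Cancellation along cycles.} We must bound $\sum_{x\in\La,y\notin\La}a_{x,y}\tilde\Theta_{x,y}(\mu)$, where $\tilde\Theta_{x,y}(\mu):=\Theta_{x,y}(\mu)+\mu(\eta_x)$. Insert \eqref{cyc}. A cycle leaves $\La$ as often as it enters. So the coefficient of $h_\gamma(\theta_z\bar\om)$ is a sum of boundedly many differences $\tilde\Theta_{x,y}(\mu)-\tilde\Theta_{x',y'}(\mu)$, with $x,x'\in\La$, $y,y'\notin\La$ and all four points in $Q+z$.

Now $\tilde\Theta_{x',y'}(\mu)=\tilde\Theta_{x,y}(\mu')$, where $\mu'$ is obtained from $\mu$ by exchanging $x$ with $x'$ and $y$ with $y'$. This permutation is a product of boundedly many bond transpositions in $Q+z$, and so is the transposition of $x$ and $y$. By the triangle inequality for $\mathsf d_{r+2R}$ we conclude that
\begin{equation}\label{Hr}
\e^2\frac d{dt}H_r\leq-\kappa\sum_{e\subset\La_r}\cD^r_e+C\sum_{z\in\partial\La_r}\bar h_z\sum_{e\subset Q+z}(\cD_e^{r+2R})^{1/2}.
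\end{equation}

\smallskip
$\bullet$ \emph{Summation over $r$.} Multiply \eqref{Hr} by $\e\exp(-\e r)$ and sum over the integers $r\geq0$. Let $I:=\sum_r\e\exp(-\e r)\sum_{e\subset\La_r}\cD^r_e$, and let $r_e$ be the least $r$ with $e\subset\La_r$. By monotonicity in $r$,
\[
\sum_e\exp(-\e r_e)\,\cD_e^{r_e+4R}\leq CI .
\]
A given bond $e$ occurs in the last sum of \eqref{Hr} for boundedly many pairs $(r,z)$, all with $|r-r_e|\leq2R$. We use $\e\bar h_z\cD^{1/2}\leq\delta\cD+\delta^{-1}\e^2\bar h_z^2$ with a small constant $\delta$, and obtain
\[
\e^2\frac d{dt}\sum_r\e\exp(-\e r)H_r\leq-\frac\kappa2I+C\e^2\sum_z\exp(-\e|z|_\infty)\,\bar h_z^2\leq-\frac\kappa2I+C\e^{2-d}.
\]
In the last step we used $\sum_{z\in\La_r}\bar h_z^2\leq C(1+r)^d$, which follows from \eqref{ergo}. Since $0\leq\sum_r\e\exp(-\e r)H_r\leq C\e^{-d}$, we get $\int_0^TI\,dt\leq C\e^{2-d}$. The terms of $I$ with $r\geq K/\e$ give \eqref{dir}.
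\end{proof}

We record three consequences of \eqref{dir}. Fix $K\geq2$ and write $\cD_e$ for $\cD_e^{2K/\e}$. In the rest of this section $\Psi$ is a function of $(\eta_x)_{x\in\La_{2K/\e}}$, and
\[
[\Psi]:=\|\Psi\|_\infty+\e^{-1}\max_{e\text{ bond}}\|\Psi^e-\Psi\|_\infty .
\]
We call $f$ \emph{$e$-odd} if $f^e=-f$. Let $f$ be $e$-odd and depend only on the sites of $\La_{2K/\e}\supset e$. Then $\mu(f)=\frac12(\mu-\mu^e)(f)$, so $|\mu(f)|\leq\cD_e^{1/2}\mu(f^2)^{1/2}$. Applying this to $\frac12(\Psi+\Psi^e)f$ gives
\begin{equation}\label{odd}
|\mu(\Psi f)|\leq\cD_e(\mu)^{1/2}\mu(\Psi^2f^2)^{1/2}+2\|\Psi^e-\Psi\|_\infty\|f\|_\infty .
\end{equation}

Let $\tau_xf(\om,\eta):=f(\theta_x\om,\eta_{\cdot+x})$. If $f(\eta)$ is $e$-odd and depends only on the sites of $\La_{K/\e}\supset e$, then \eqref{dir} and \eqref{odd} give, for any numbers $c_x$,
\begin{equation}\label{basic}
\e^{d-1}\sum_{x\in\La_{K/\e}}|c_x|\int_0^T|\mu_s(\Psi\,\tau_xf)|\,ds\leq C\|f\|_\infty[\Psi]\Bigl(\e^d\sum_{x\in\La_{K/\e}}c_x^2\Bigr)^{1/2}.
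\end{equation}
Let $\cG$ be the space of local functions of $\eta$, and let $\cG_0:=\{f\in\cG:\nu_\rho(f)=0\text{ for all }\rho\}$. Put $\eta_A:=\prod_{x\in A}\eta_x$. The space $\cG_0$ is spanned by the differences $\eta_A-\eta_{A'}$ with $|A|=|A'|$, hence by the odd functions $\eta_{A^e}-\eta_A$. So \eqref{basic} holds for every $f\in\cG_0$ and small $\e$, with a constant depending on $f$.

Finally, let $\iota_\delta$ be a standard mollifier supported in the ball of radius $\delta<1$. Put $\rho^\e(x):=\eta_{\lfloor x/\e\rfloor}$ for $x\in\R^d$, and $\rho^{\e,\delta}:=\rho^\e*\iota_\delta$.

\begin{Lemma}\label{replace}
Let $|A|=k$, $|c_x|\leq1$, $[\Psi]\leq1$ and $t\leq T$. Then, as $\e\downarrow0$,
\[
\Bigl|\e^d\sum_{x\in\La_{K/\e}}c_x\int_0^t\mu_s\bigl(\Psi\,[\eta_{A+x}-\rho^{\e,\delta}(\e x)^k]\bigr)ds\Bigr|\leq C_k\delta+o(1),
\]
where $C_k$ does not depend on $A$.
\end{Lemma}

\begin{proof}
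The function $\rho^{\e,\delta}(\e x)^k$ is a convex combination of products $\eta_{x+y_1}\cdots\eta_{x+y_k}$ with $|y_j|_\infty\leq\delta/\e+1$, and the weights do not depend on $x$. The tuples with a repeated point have total weight $o(1)$. For the others, $A$ is carried to $A':=\{y_1,\dots,y_k\}$ by at most $Ck\delta/\e$ bond transpositions, if $\e$ is small. So $\eta_A-\eta_{A'}$ is a sum of that many odd functions bounded by one. By \eqref{basic} each of them contributes $O(\e)$.
\end{proof}

\section{Fick's law by two-scale convergence}\label{s:fick}

\begin{Proposition}\label{fick}
Let $\varphi\in C_c^\infty(\R^d)$, and let $\Psi=1$ or $\Psi=\pi^\e(\varphi)$. Then
\[
\lim_{\delta\downarrow0}\limsup_{\e\downarrow0}\ \sup_{\mu_0}\ \sup_{t\leq T}\Bigl|\int_0^t\mu_s\Bigl(\Psi\bigl[\e^{-2}\cL\pi^\e(\varphi)-\Gamma_\varphi(\rho^{\e,\delta})\bigr]\Bigr)ds\Bigr|=0 .
\]
\end{Proposition}

\begin{proof}
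Take $K\geq2$ such that $\varphi$ is supported in $[-K/2,K/2]^d$. Note that $\Psi$ is bounded and $\|\Psi^e-\Psi\|_\infty\leq C\e^{d+1}$. Fix a sequence $\e\downarrow0$, together with initial laws and times $t$ depending on $\e$. It suffices to bound the upper limit along some subsequence by a function of $\delta$ which tends to zero and does not depend on the sequence.

\smallskip
$\bullet$ \emph{Step 1: the current.} Let $G$ be one of the derivatives $\partial_i\varphi$. For a function $f(\om,\eta)$ put
\[
\cJ_\e^G(f):=\e^{d-1}\sum_xG(\e x)\int_0^t\mu_s\bigl(\Psi\,\tau_xf(\bar\om,\cdot)\bigr)ds .
\]
Write $\varphi_x:=\varphi(\e x)$. By \eqref{gen} and \eqref{cyc}, $\e^{-d}\cL\pi^\e(\varphi)$ is the sum over $z$ of
\begin{multline}\label{Lpi}
\frac12\sum_ys_{z,y}(\eta_z-\eta_y)(\varphi_y-\varphi_z)\\
+\sum_\gamma h_\gamma(\theta_z\bar\om)\sum_{(x,y)\in\gamma+z}\bigl[(\eta_x-\eta_y)^2-(\eta_z-\eta_{z+e_1})^2\bigr](\varphi_y-\varphi_x).
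\end{multline}
The subtracted square does not change the sum over a cycle. All the functions of $\eta$ in \eqref{Lpi} belong to $\cG_0$. Hence Taylor's formula and \eqref{basic} give
\begin{equation}\label{current}
\int_0^t\mu_s\bigl(\Psi\,\e^{-2}\cL\pi^\e(\varphi)\bigr)ds=\sum_i\cJ_\e^{\partial_i\varphi}(\cW_i)+O(\e),
\end{equation}
where
\[
\cW:=\frac12\sum_yy\,s_{0,y}(\eta_0-\eta_y)+\sum_\gamma h_\gamma\sum_{(x,y)\in\gamma}(y-x)(\eta_x-\eta_y)^2 .
\]
In the same way, for every function $X$ of $(\eta_x)_{x\in\La_{2K/\e}}$,
\begin{equation}\label{weight}
\Bigl|\int_0^t\mu_s\bigl(X\,\e^{-2}\cL\pi^\e(\varphi)\bigr)ds\Bigr|\leq C[X].
\end{equation}

\smallskip
$\bullet$ \emph{Step 2: the limit functional.} We fix $G$ and drop it from the notation. Tensor products below are algebraic. By \eqref{basic} and separability, along a subsequence $\cJ_\e$ converges to a linear functional $\cJ$ on $C(\Omega)\otimes\cG_0$. Since $G(\cdot+\e z)-G=O(\e)$, \eqref{basic} also gives $\cJ(\tau_zf)=\cJ(f)$.

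Let $f\in C(\Omega)\otimes\cG$. Then $\cL f\in C(\Omega)\otimes\cG_0$, because every $\nu_\rho$ is invariant. We claim that
\begin{equation}\label{JL}
\cJ(\cL f)=0 .
\end{equation}
Put $X:=\e^{d+1}\sum_xG(\e x)\tau_xf(\bar\om,\cdot)$. Then $[X]=O(\e)$ and
\[
\e^{-2}\cL(\Psi X)=\Psi\,\e^{-2}\cL X+X\e^{-2}\cL\Psi+O(\e^d).
\]
Apply $\int_0^t\mu_s(\cdot)\,ds$. The left-hand side gives $\mu_t(\Psi X)-\mu_0(\Psi X)=O(\e)$. The first term on the right gives $\cJ_\e(\cL f)$, and the second gives $O(\e)$ by \eqref{weight}. This proves \eqref{JL}.

Along a further subsequence the measures
\[
M_\e(f):=\e^d\sum_{x\in\La_{K/\e}}\int_0^T\mu_s(\tau_xf(\bar\om,\cdot))\,ds
\]
converge weakly to a translation invariant measure $M$ on the compact space $\Omega\times\{0,1\}^{\Z^d}$. By \eqref{ergo} its first marginal is $T(2K)^d\cP$. By \eqref{basic} it vanishes on $C(\Omega)\otimes\cG_0$, so $\eta$ is exchangeable given $\om$. The mixing measure in de Finetti's theorem is a shift invariant function of $\om$, hence a.s.\ constant. Thus
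\[
M=\cP\otimes\int_{[0,1]}\nu_\rho\,m(d\rho)
\]
for a measure $m$ of mass $T(2K)^d$.

If $w\in C(\Omega)\otimes\cG$ is $\{0,e_i\}$-odd, then \eqref{dir} and \eqref{odd} give $|\cJ_\e(w)|\leq CM_\e(w^2)^{1/2}+O(\e^d)$. By the Riesz theorem there is a Borel function $F_i$ with $\|F_i\|_{L^2(M)}\leq C$ such that $\cJ(w)=M(F_iw)$ for all such $w$. For $e=\{z,z+e_i\}$ put $F_e:=\tau_zF_i$. By translation invariance, $\cJ(w)=M(F_ew)$ for all $e$-odd $w$.

\smallskip
$\bullet$ \emph{Step 3: localization in the density.} We shall use the following fact, which is proved by approximation with local functions. If $|A|=k$ and $\operatorname{dist}(0,A)\to\infty$, then
\begin{equation}\label{far}
\E\nu_\rho(F\eta_A)\to\rho^k\,\E\nu_\rho(F)\qquad\text{for all }F\in L^1(\cP\otimes\nu_\rho).
\end{equation}
Below, all limits under the integral in $m$ are dominated by a multiple of $\sum_i\|F_i\|_{L^2(\cP\otimes\nu_\rho)}$.

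Consider a finite relation $\sum_ew_e=0$, where $w_e\in\cG$ is $e$-odd. Multiply it by $g\,\eta_A$, with $g\in C(\Omega)$ and $A$ far from the origin, and apply $\cJ$. By \eqref{far},
\[
\int\rho^k\,\E\Bigl[g\sum_e\nu_\rho(F_ew_e)\Bigr]m(d\rho)=0\qquad\text{for all }k\geq0 .
\]
So $\sum_e\nu_\rho(F_ew_e)=0$ for $m\otimes\cP$-a.e.\ $(\rho,\om)$. These relations form a vector space of countable dimension. Therefore, for a.e.\ $(\rho,\om)$, the formula
\[
J_{\rho,\om}\Bigl(\sum_ew_e\Bigr):=\sum_e\nu_\rho(F_e(\om,\cdot)w_e)
\]
defines a linear functional on $\cG_0$. It satisfies $J_{\rho,\theta_z\om}(f)=J_{\rho,\om}(\tau_zf)$. It vanishes for $\rho\in\{0,1\}$, since odd functions vanish on constant configurations.

For $f\in L^2(\cP)\otimes\cG_0$ put $\cJ_\rho(f):=\E[J_{\rho,\om}(f(\om,\cdot))]$. Then $\cJ=\int\cJ_\rho\,m(d\rho)$ on $C(\Omega)\otimes\cG_0$. We approximate $h_\gamma$ by the functions $g_k$, using \eqref{basic} and Definition \ref{typ}, and obtain also
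\begin{equation}\label{JW}
\lim_\e\cJ_\e(\cW)=\int\cJ_\rho(\cW)\,m(d\rho).
\end{equation}

For $m$-a.e.\ $\rho\in(0,1)$ define $u$, which depends on $\rho$, by
\[
u(\om,A)-u(\om,A'):=J_{\rho,\om}(\zeta_A-\zeta_{A'}),\qquad|A|=|A'| .
\]
Then $\nabla_{0,e_i}u(B)=\nu_\rho(F_i\,\zeta_B(\zeta_{e_i}-\zeta_0))$. By Bessel's inequality $\Xi_{0,e_i}(u)^2\leq2\nu_\rho(F_i^2)$, so $u\in\cH$ by \eqref{move}. Its slope is $\chi^{-1/2}P(\rho)$, where
\[
P_j(\rho):=\cJ_\rho(\eta_{e_j}-\eta_0),\qquad\int|P|\,dm\leq C .
\]
If $\sum_Ac_A\zeta_A\in\cG_0$, the coefficients of each degree add up to zero, so $J_{\rho,\om}(\sum_Ac_A\zeta_A)=\sum_Ac_Au(\om,A)$. Lemma \ref{duality} then gives
\begin{equation}\label{Jdual}
J_{\rho,\om}(\cL\zeta_A)=\bL_\rho u(A),\qquad J_{\rho,\om}(\cA^\gamma\zeta_A)=\bA^\gamma u(A).
\end{equation}
In particular $\cJ_\rho(\cL\eta_0)=0$, by \eqref{cons}.

\smallskip
$\bullet$ \emph{Step 4: $u$ is harmonic.} We show by induction on $k$ that
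\[
\int\rho^k\cJ_\rho(\cL f)\,m(d\rho)=0\qquad\text{for all }f\in C(\Omega)\otimes\cG .
\]
The case $k=0$ is \eqref{JL}. Assume the claim for $k$ and apply it to $f\eta_z$. For large $|z|$,
\[
\cJ_\rho(\cL(f\eta_z))=\cJ_\rho(\eta_z\,\cL f)+\cJ_\rho(\tau_{-z}f\;\cL\eta_0).
\]
We average over $z\in\La_{2r}\setminus\La_r$ and let $r\to\infty$. The first term tends to $\rho\,\cJ_\rho(\cL f)$ by \eqref{far}. The second tends to $\E\nu_\rho(f)\,\cJ_\rho(\cL\eta_0)=0$, by the mean ergodic theorem for $\cP\otimes\nu_\rho$. This proves the claim for $k+1$.

It follows that, for $m$-a.e.\ $\rho$, $\cJ_\rho(g_k\,\cL\eta_A)=0$ for all $k$ and $A$. By \eqref{Jdual}, $u$ is harmonic. By Theorem \ref{corr}, $u=u^\xi$ with $\xi=\chi^{-1/2}P(\rho)$.

For $\xi'\in\R^d$ we have
\[
\sum_{(x,y)\in\gamma}\xi'\cdot(y-x)(\eta_x-\eta_y)^2=\sqrt\chi\sum_{x\in Q}\lambda_{\xi'}(x)\,\cA^\gamma\zeta_x .
\]
So \eqref{Jdual} gives $J_{\rho,\om}(\xi'\cdot\cW)=-\sqrt\chi\,\fb_0(u,\lambda_{\xi'})$. By \eqref{Dsharp} we obtain Fick's law,
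\begin{equation}\label{microfick}
\cJ_\rho(\cW)=-D^\sharp(\rho)P(\rho)\qquad\text{for $m$-a.e.\ }\rho\in[0,1].
\end{equation}
For $\rho\in\{0,1\}$ both sides vanish.

\smallskip
$\bullet$ \emph{Step 5: identification of $P$.} Let $A=\{ne_1,2ne_1,\dots,kne_1\}$. Shift its points by $e_j$ one at a time, and use translation invariance and \eqref{far}. This gives
\[
\lim_{n\to\infty}\cJ(\eta_{A+e_j}-\eta_A)=\int k\rho^{k-1}P_j(\rho)\,m(d\rho).
\]
On the other hand, by summation by parts,
\[
\cJ_\e(\eta_{A+e_j}-\eta_A)=-\e^d\sum_x\partial_jG(\e x)\int_0^t\mu_s(\Psi\eta_{A+x})\,ds+O(\e).
\]
We apply Lemma \ref{replace}, whose constant does not depend on $n$. For $\psi(\rho)=\rho^k$, and hence for every polynomial $\psi$, we get
\begin{equation}\label{chain}
\limsup_\e\Bigl|\int\psi'P_j\,dm+\int_0^t\mu_s\Bigl(\Psi\int\partial_jG\;\psi(\rho^{\e,\delta})\,dx\Bigr)ds\Bigr|\leq C_\psi\delta .
\end{equation}
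For $\psi\in C^1([0,1])$ the left-hand side is therefore at most
\[
\inf\bigl\{C\|\psi-\tilde\psi\|_{C^1}+C_{\tilde\psi}\delta:\tilde\psi\text{ polynomial}\bigr\}.
\]
This bound tends to zero with $\delta$ and does not depend on the sequence.

We use it with $G=\partial_i\varphi$ and $\psi(\rho)=\int_0^\rho D^\sharp_{ij}$, which is $C^1$ by Section \ref{s:corr}, and we sum over $i,j$. Only the symmetric part $D$ of $D^\sharp$ contributes against $\partial^2_{ij}\varphi$. Together with \eqref{current}, \eqref{JW} and \eqref{microfick}, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

Let $\mathbb Q^\e$ be the law of $(\rho^\e_t)_{t\leq T}$ on the Skorohod space of $\cK$-valued paths. For $\varphi\in C_c(\R^d)$, the difference between $\int\varphi\rho^\e dx$ and $\pi^\e(\varphi)$ tends to zero uniformly in $\eta$. We prove that $\{\mathbb Q^\e\}$ is relatively compact as $\e\downarrow0$, and that its limit points are concentrated on weak solutions starting from $\rho_0$. There is at most one such solution by Lemma \ref{uniq}, and \eqref{HL} follows because this solution is a continuous path. Existence follows too, since for every $\rho_0$ there are product measures $\mathfrak m_\e$ as in the theorem.

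\subsection{Relative compactness}
Fix $\varphi\in C_c^\infty(\R^d)$. We have
\[
\e^{-2}\cL(\pi^\e(\varphi)^2)=2\pi^\e(\varphi)\,\e^{-2}\cL\pi^\e(\varphi)+O(\e^d).
\]
By Dynkin's formula and Proposition \ref{fick}, for $k=1,2$ the expectation of
\begin{equation}\label{approxmart}
\pi^\e_t(\varphi)^k-\pi^\e_0(\varphi)^k-k\int_0^t\pi_s^\e(\varphi)^{k-1}\Gamma_\varphi(\rho_s^{\e,\delta})\,ds
\end{equation}
tends to zero as $\e\downarrow0$ and then $\delta\downarrow0$. The convergence is uniform in $t\leq T$ and in the initial configuration.

Since $\Gamma_\varphi$ is bounded, the expectation of $(\pi^\e_t(\varphi)-\pi^\e_0(\varphi))^2$ is at most $Ct+o(1)$, with the same uniformity. By the strong Markov property, Aldous' criterion \cite[Chapter 4]{KL} holds for the bounded processes $\pi^\e_t(\varphi)$. Their jumps vanish as $\e\downarrow0$, and $\cK$ is compact. Hence $\{\mathbb Q^\e\}$ is relatively compact, and every limit point $\mathbb Q$ is concentrated on continuous paths. By assumption these paths start from $\rho_0$.

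\subsection{Characterization of the limit points}
Put $X_t:=\int\varphi\rho_t\,dx$. The map $\rho\mapsto\Gamma_\varphi(\rho*\iota_\delta)$ is continuous on $\cK$, and it converges boundedly to $\Gamma_\varphi$ as $\delta\downarrow0$. By the Markov property and the uniformity in \eqref{approxmart}, the processes
\[
N_t:=X_t-X_0-\int_0^t\Gamma_\varphi(\rho_s)\,ds\qquad\text{and}\qquad X_t^2-2\int_0^tX_s\Gamma_\varphi(\rho_s)\,ds
\]
are bounded continuous $\mathbb Q$-martingales. By It\^o's formula $\langle N\rangle$ is then a martingale, so $N\equiv0$. Using a countable dense family of test functions, we obtain the identity of Definition \ref{weak} for all $\varphi$, $\mathbb Q$-a.s.

It remains to bound the gradient. For $q\in[-K,K]^d$ write $\rho^{\e,\delta}(q)=\sum_xk_x(q)\eta_x$. The weights satisfy $k_x\geq0$, $\sum_xk_x=1$ and $\int_{\R^d}k_x(q)\,dq=\e^d$. Consider
\[
\Psi_q:=\e^{-1}\bigl(\rho^{\e,\delta}(q+\e e_j)-\rho^{\e,\delta}(q)\bigr)=\e^{-1}\sum_xk_x(q)(\eta_{x+e_j}-\eta_x).
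\]
We have $\|\Psi_q^e-\Psi_q\|_\infty\leq C_\delta\e^{d+1}$. So \eqref{odd} gives
\[
\mu_t(\Psi_q^2)\leq\e^{-1}\sum_xk_x(q)\,\cD_{\{x,x+e_j\}}(\mu_t)^{1/2}\mu_t(\Psi_q^2)^{1/2}+C_\delta\e^d .
\]
Hence $\mu_t(\Psi_q^2)\leq\e^{-2}\sum_xk_x(q)\cD_{\{x,x+e_j\}}(\mu_t)+2C_\delta\e^d$. We integrate in $q$ and $t$, use \eqref{dir}, and let $\e\downarrow0$. This shows that the $\mathbb Q$-expectation of $\int_0^T\int_{[-K,K]^d}|\nabla(\rho_t*\iota_\delta)|^2$ is bounded uniformly in $\delta$. By Fatou's lemma, $\nabla\rho\in L^2([0,T]\times[-K,K]^d)$ $\mathbb Q$-a.s. This completes the proof. \qed

\appendix

\section{Uniqueness of the weak solution}\label{a:uniq}

We use the doubling of variables for parabolic equations \cite{Ca}, with the treatment of anisotropic diffusion due to Chen and Perthame \cite{CP}. We give the proof because our solutions are not integrable and $D$ is only known to be continuous.

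\begin{Lemma}\label{uniq}
Two weak solutions $\rho,\rho'$ of \eqref{pde} with $\rho_0=\rho_0'$ coincide.
\end{Lemma}

\begin{proof}
Put $u:=\rho_t(x)$ and $v:=\rho'_t(y)$. As a function on $[0,T]\times\R^{2d}$, $u-v$ belongs to $L^2(0,T;H^1_{\rm loc})$, and its time derivative belongs to $L^2(0,T;H^{-1}_{\rm loc})$. So it is continuous in time with values in $L^2_{\rm loc}$, and the chain rule applies. Let $S$ be smooth, even and convex, and let $0\leq\Upsilon\in C_c^\infty(\R^{2d})$. Then
\begin{align*}
\frac d{dt}\iint\Upsilon S(u-v)={}&-\iint\Upsilon S''(u-v)\bigl[\nabla u\cdot D(u)\nabla u+\nabla v\cdot D(v)\nabla v\bigr]\\
&-\iint S'(u-v)\bigl[\nabla_x\Upsilon\cdot D(u)\nabla u-\nabla_y\Upsilon\cdot D(v)\nabla v\bigr].
\end{align*}
With $\Sigma:=D^{1/2}$, the first bracket is at least $2\nabla u\cdot\Sigma(u)\Sigma(v)\nabla v$. Define
\[
Y(u,v):=\int_v^uS'(r-v)D(r)\,dr,\qquad Z(u,v):=\int_v^u\!\!\int_v^rS''(r-r')\Sigma(r)\Sigma(r')\,dr'dr .
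\]
Then $\partial_uY=S'(u-v)D(u)$ and $\partial_v\partial_uZ=-S''(u-v)\Sigma(u)\Sigma(v)$. Integrating by parts, we bound the time derivative above by
\[
\sum_{i,j}\iint\Bigl[\partial_{x_i}\partial_{x_j}\Upsilon\,Y_{ij}(u,v)+\partial_{y_i}\partial_{y_j}\Upsilon\,Y_{ij}(v,u)+2\partial_{x_i}\partial_{y_j}\Upsilon\,Z_{ij}(u,v)\Bigr].
\]
We integrate in time and let $S$ run through mollifications of $|\cdot|$. Since $D$ is continuous, $Y(u,v)$, $Y(v,u)$ and $Z(u,v)$ all converge boundedly to the symmetric matrix $\int_{u\wedge v}^{u\vee v}D(r)\,dr$. The derivatives of $\Upsilon$ then combine into $(\partial_{x_i}+\partial_{y_i})(\partial_{x_j}+\partial_{y_j})\Upsilon$.

Now take $\Upsilon=\varphi(x)\iota_\delta(x-y)$ with $0\leq\varphi\in C_c^\infty(\R^d)$, and let $\delta\downarrow0$. We get
\[
\int\varphi|\rho_t-\rho'_t|\,dx\leq C\int_0^t\!\!\int|\nabla^2\varphi|\,|\rho_s-\rho'_s|\,dx\,ds .
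\]
By a cutoff this extends to $\varphi(x)=\exp(-\sqrt{1+|x|^2})$, for which $|\nabla^2\varphi|\leq C\varphi$. Gronwall's lemma concludes the proof.
\end{proof}

\section{Proof of Proposition \ref{shear}}\label{a:shear}

For a shear flow, $\theta_{e_1}\om=\om$ a.s.

\smallskip
$\bullet$ \emph{Proof of} (i). Fix $\om$ with this property and such that \eqref{ergo} holds for all $g\in C(\Omega)$. Suppose that \eqref{HL} holds for a continuous path $(\rho_t)_{t\leq T}$.

Join the opposite faces of $\La_n$ by bonds, and define the rates on this torus by the same formulas. They are again doubly stochastic. So the first step in the proof of Proposition \ref{entropy} applies on the torus, with no boundary term. The initial entropy relative to $\nu_{1/2}$ is at most $C\e^{-d}$. Letting $n\to\infty$, we obtain \eqref{dir}, and also $H_r\leq C\e^{-d}$ for all $r$ and $t$. Hence \eqref{basic} and Lemma \ref{replace} hold. Moreover, the entropy inequality gives
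\[
\int G\,(\rho_t-\tfrac12)\,dx\leq C+\tfrac18\int G^2dx\qquad\text{for all }G\in C_c(\R^d),
\]
so $\rho_t-\frac12\in L^2(\R^d)$.

Let $G\in C_c^\infty(\R^d)$ and $g\in C(\Omega)$. Put $f_x:=G(\e x)g(\theta_x\om)$ and $X:=\e^{d+1}\sum_xf_x\eta_x=O(\e)$. Then
\[
\e^{-2}\cL X=\frac{\e^{d-1}}2\sum_{x,j}(f_{x+e_j}-f_x)(\eta_x-\eta_{x+e_j})+\e^{d-1}\sum_xc_x(f_{x+e_1}-f_x)(\eta_x-\eta_{x+e_1})^2 .
\]
Apply $\int_0^t\mu_s(\cdot)\,ds$ and let $\e\downarrow0$. The left-hand side vanishes. By \eqref{basic}, the first term on the right is bounded in the limit by $C(\sum_j\E[(\partial_jg)^2])^{1/2}$, with $C$ independent of $g$. In the second term, $f_{x+e_1}-f_x=\e\,\partial_1G(\e x)g(\theta_x\om)+O(\e^2)$. By Lemma \ref{replace}, \eqref{HL} and \eqref{ergo}, this term converges to
\[
\E[b_1g]\int_0^t\!\!\int\partial_1G\;\rho_s(1-\rho_s)\,dx\,ds .
\]
As $\|b_1\|_{-1}=\infty$ and $C(\Omega)$ is dense in $L^2(\cP)$, the double integral must vanish for all $G$ and $t$.

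So, for a.e.\ $s$, the integrable function $(\rho_s-\frac12)^2=\frac14-\rho_s(1-\rho_s)$ does not depend on $x_1$. It is therefore zero. By continuity $\rho_0\equiv\frac12$, which contradicts the choice of $\mathfrak m_\e$.

\smallskip
$\bullet$ \emph{Proof of} (ii). Let $u:=u^{e_1}$. Since $\theta_{e_1}\om=\om$, we have $u(e_1+e_j)-u(e_1)=u(e_j)-u(0)$. So $u(e_1)-u(0)$ is shift invariant, and hence equal to $1$. By Lemma \ref{trace}, $u(\{0,e_1\})=u(\{-e_1,0\})$. The equation $\bL_\rho u(0)=0$ thus becomes
\[
\sum_ys_{0,y}(u(y)-u(0))+\alpha b_1=0 .
\]
Since $s$ is deterministic, $\lambda_{e_1}$ is orthogonal to all functions of slope zero. For bounded $g$ and $v:=v_{g,\{0\}}$ we get
\[
\alpha\,\E[b_1g]=(u-\lambda_{e_1},v),\qquad\|v\|^2=\frac12\sum_j\E[(\partial_jg)^2].
\]
Therefore $D_{11}(\rho)=\|\lambda_{e_1}\|^2+\|u-\lambda_{e_1}\|^2\geq\frac12+2\alpha^2\|b_1\|_{-1}^2$. \qed

\begin{thebibliography}{99}
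\bibitem{CLR} P.~Caputo, T.M.~Liggett, T.~Richthammer. Proof of Aldous' spectral gap conjecture. J. Amer. Math. Soc. {\bf 23} (2010).
\bibitem{Ca} J.~Carrillo. Entropy solutions for nonlinear degenerate problems. Arch. Ration. Mech. Anal. {\bf 147} (1999).
\bibitem{CP} G.-Q.~Chen, B.~Perthame. Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 20} (2003).
\bibitem{F1} A.~Faggionato. Random walks and exclusion processes among random conductances on random infinite clusters: homogenization and hydrodynamic limit. Electron. J. Probab. {\bf 13} (2008).
\bibitem{Fh} A.~Faggionato. Stochastic homogenization of random walks on point processes. arXiv:2009.08258.
\bibitem{F} A.~Faggionato. Hydrodynamic limit of simple exclusion processes in symmetric random environments via duality and homogenization. arXiv:2011.11361.
\bibitem{FM} A.~Faggionato, F.~Martinelli. Hydrodynamic limit of a disordered lattice gas. Probab. Theory Relat. Fields {\bf 127} (2003).
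\bibitem{Fr} J.~Fritz. On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan. Comm. Math. Phys. {\bf 133} (1990).
\bibitem{FGW} T.~Funaki, C.~Gu, H.~Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.
\bibitem{GJ} P.~Gon\c{c}alves, M.~Jara. Scaling limits for gradient systems in random environment. J. Stat. Phys. {\bf 131} (2008).
\bibitem{HTV} I.~Horv\'ath, B.~T\'oth, B.~Vet\H{o}. Relaxed sector condition. Bull. Inst. Math. Acad. Sin. (N.S.) {\bf 7} (2012).
\bibitem{KL} C.~Kipnis, C.~Landim. \emph{Scaling limits of interacting particle systems}. Springer, 1999.
\bibitem{Ko} K.~Komoriya. Hydrodynamic limit for asymmetric mean zero exclusion processes with speed change. Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 34} (1998).
\bibitem{KT} G.~Kozma, B.~T\'oth. Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices. Ann. Probab. {\bf 45} (2017).
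\bibitem{LY} C.~Landim, H.-T.~Yau. Fluctuation-dissipation equation of asymmetric simple exclusion processes. Probab. Theory Relat. Fields {\bf 108} (1997).
\bibitem{LP} D.A.~Levin, Y.~Peres. P\'olya's theorem on random walks via P\'olya's urn. Amer. Math. Monthly {\bf 117} (2010).
\bibitem{Li} T.M.~Liggett. \emph{Interacting particle systems}. Springer, 1985.
\bibitem{N} K.~Nagy. Symmetric random walk in random environment in one dimension. Period. Math. Hungar. {\bf 45} (2002).
\bibitem{O} K.~Oelschl\"ager. Homogenization of a diffusion process in a divergence-free random field. Ann. Probab. {\bf 16} (1988).
\bibitem{Q} J.~Quastel. Bulk diffusion in a system with site disorder. Ann. Probab. {\bf 34} (2006).
\bibitem{SVY} S.~Sethuraman, S.R.S.~Varadhan, H.-T.~Yau. Diffusive limit of a tagged particle in asymmetric simple exclusion processes. Comm. Pure Appl. Math. {\bf 53} (2000).
\bibitem{T1} B.~T\'oth. Quenched central limit theorem for random walks in doubly stochastic random environment. Ann. Probab. {\bf 46} (2018).
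\bibitem{T2} B.~T\'oth. Central limit theorem for random walk in degenerate divergence-free random environment: $\mathcal H_{-1}$ reloaded with relaxed ellipticity. arXiv:2602.16479.
\bibitem{V} S.R.S.~Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 31} (1995).
\bibitem{X} L.~Xu. \emph{Diffusive scaling limit for mean zero asymmetric simple exclusion processes}. Ph.D. thesis, New York University, 1993.
\end{thebibliography}

\end{document}
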